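\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\Im}{\operatorname{Im}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{coro}[theorem]{Corollary}
\newtheorem{defi}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Moderate deviations for the Anderson Green function]{Moderate deviations for the Green function of the Anderson model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We bound the fluctuations of $\log|G_z(0,y)|$, where $G_z$ is the Green function of the Anderson model on $\Z^d$, at every non-real energy and at real energies in the regime of fractional moment localization. The variance is $O(|y|\log|y|)$; Sodin had raised the problem of proving that it is $o(|y|^2)$. We also obtain exponential moderate deviation bounds around a deterministic norm, and the logarithm of every localized eigenfunction up to an error $O(\sqrt{|y|}\log|y|)$. The proof uses mesoscopic shortcuts resembling those of Garet and Marchand for the chemical distance, a comparison principle that survives destructive interference, and Alexander's approximation of subadditive functions.
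\end{abstract}

\maketitle

\section{Introduction and results}

We work with the Anderson model on $\Z^d$, $d\ge2$, that is, with the self-adjoint operator on $\ell^2(\Z^d)$ given by
$$(H\psi)(x)=\sum_{x'\sim x}\psi(x')+V_x\psi(x).$$
The $V_x$ are i.i.d.\ real random variables with a bounded density, and $\E|V_0|^\kappa<\infty$ for some $\kappa>0$. For $\Im z>0$, let $G_z(x,y)=\langle\delta_x,(H-z)^{-1}\delta_y\rangle=G_z(y,x)$. Lebesgue-almost every real $E$ is \emph{admissible}, meaning that almost surely all the limits $G_E(x,y)=\lim_{\eta\downarrow0}G_{E+i\eta}(x,y)$ exist and are finite. Throughout, $z$ is a point of the upper half-plane or an admissible energy. We write $|x|$ for the supremum norm, $\Lambda_r(x)=\{u\in\Z^d:|u-x|\le r\}$ and $\Lambda_r=\Lambda_r(0)$.

Our hypothesis is the usual localization condition:
\begin{equation}\label{loc}
\exists\, s\in(0,1),\ A,B>0\quad\forall y\in\Z^d\qquad \E|G_z(0,y)|^s\le Ae^{-B|y|}.
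\end{equation}
By the Combes--Thomas bound, it holds whenever $\Im z>0$. It also holds at all admissible energies when the disorder is large; see Aizenman and Molchanov \cite{AM}, and \cite{AW} for other regimes. Let $\mathcal L$ be the set of admissible energies that satisfy \eqref{loc}.

Condition \eqref{loc} does not tell us how $\log|G_z(0,y)|$ fluctuates. In dimension two, physicists predict the behaviour of first-passage percolation, with a variance of order $|y|^{2/3}$ \cite{SOP,MGL,IGGLM}. The rigorous results concern real energies lying below the spectrum, where the Green function is, up to a sign, a sum of positive weights over paths. In that setting Zerner \cite{Ze} proved a shape theorem, and Sodin \cite{So} a tail bound and a sublinear variance bound. At other energies the weights have signs or phases, and they can cancel. Sodin \cite[Section~4]{So} observed that no rigorous bound was then available for non-real $z$ and $d\ge2$. He singled out the estimate
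$$\Var\log|G_z(0,y)|=o(|y|^2)$$
as unproved, even when the path expansion converges. We know of no later published bound. We prove the following.

\begin{theorem}\label{main}
Assume \eqref{loc}, which is automatic if $\Im z>0$. There is a constant $C$ such that
\begin{equation}\label{var}
\forall y\in\Z^d\setminus\{0\}\qquad \Var\log|G_z(0,y)|\le C|y|\log(1+|y|).
\end{equation}
There are a norm $\gamma_z$ on $\R^d$ and constants $A,B,C>0$ such that, for all $y\ne0$,
\begin{equation}\label{moder}
\forall\lambda\ge C\log(1+|y|)\qquad
\P\left(\frac{\big|\log|G_z(0,y)|+\gamma_z(y)\big|}{\sqrt{|y|}}>\lambda\right)\le Ae^{-B\lambda}.
\end{equation}
Almost surely, for every eigenvalue $E$ of $H$ that belongs to $\mathcal L$ and every corresponding eigenfunction $\psi$,
\begin{equation}\label{eigen}
\log|\psi(y)|=-\gamma_E(y)+O\big(\sqrt{|y|}\log|y|\big)\qquad(|y|\to\infty).
\end{equation}
\end{theorem}

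The constants in \eqref{var} and \eqref{moder} depend only on $d$, the law of $V_0$, a bound on $|z|$ and the constants in \eqref{loc}. The existence of $\gamma_z$ is a soft consequence of subadditivity, and the content of \eqref{moder} and \eqref{eigen} lies in the error terms. Note that \eqref{eigen} includes a pointwise lower bound on $|\psi|$; for lower bounds on a strip, see Goldsheid and Sodin \cite{GS}. We do not reach the predicted exponent $2/3$. Our proof also works for $d=1$, where the variance is linear, so an improvement of the exponent would have to use $d\ge2$. We say nothing about real energies at which \eqref{loc} fails, such as those of the absolutely continuous spectrum recently announced for $d\ge3$ in \cite{OA}.

Fix $z$ and set
$$T(x,y)=-\log|G_z(x,y)|,\qquad h(y)=\E\,T(0,y).$$
We would like to treat $T$ as a passage time. However, it can be negative, it does not satisfy the triangle inequality, and a cancellation can make it huge between two neighbours. We therefore modify it at a mesoscopic scale $t$, a positive integer, as Garet and Marchand \cite{GM} did for the chemical distance in percolation. In a box $\Lambda_N$, join any two distinct points $u,v$ by a \emph{black} edge of length $T(u,v)^++t$. If $|u-v|\le t$, join them also by a \emph{red} edge of length $Kt$, where $K$ is a constant. Let $D^t$ be the resulting shortest-path distance on $\Lambda_N$. We shall see that $|D^t-T|\le2t$ outside an event of probability $e^{-ct}$, and Theorem~\ref{main} will follow from the next statement.

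\begin{theorem}\label{mainD}
Assume \eqref{loc}. There are constants $K,L,C$ such that, if $n=|y|$ is large enough, $t\in[C\log n,n]$ and $D^t$ is built in $\Lambda_{Ln}$, then
\begin{gather}
\Var D^t(0,y)\le Ctn,\label{varD}\\
\forall u\ge2\qquad\P\big(|D^t(0,y)-\E D^t(0,y)|>u\big)\le2e^{-u^2/(Ctn)}+e^{-t/C}.\label{devD}
\end{gather}
There are a norm $\gamma_z$ and a constant $C$ such that
\begin{equation}\label{bias}
\forall y\ne0\qquad -C\le h(y)-\gamma_z(y)\le C\sqrt{|y|}\log(1+|y|).
\end{equation}
\end{theorem}

Two different errors have to be estimated, as in Kesten \cite{Ke} and in \cite{GM}:
\begin{itemize}
\item the random one, $T(0,y)-h(y)$;
\item the deterministic one, $h(y)-\gamma_z(y)$.
\end{itemize}

For the first, our red edges resemble those of \cite{GM}, from which we take the choice of $t$ proportional to the deviation $\lambda$. There, the price of a red edge is justified by the Antal--Pisztora estimate \cite{AP}; we prove an analogue for $T$. Garet and Marchand then apply the inequalities of Boucheron, Lugosi and Massart \cite{BLM}, using that a resampled box can only increase the distance if it meets a chosen geodesic. This fails here, because a change near any other path can cancel the contribution of the geodesic. Our substitute is a comparison principle, Lemma~\ref{three}(iii), which lets us resample an entire sphere of $D^t$ at a cost $O(t)$. We then reveal the potential sphere by sphere. Martingales along growing metric balls come from Zhang \cite{Zh} and Armstrong, Cardaliaguet and Souganidis \cite{ACS}; an approximately local version appears in \cite{AC}.

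For the second, we follow Alexander \cite{Al}, as does \cite{GM}. No BK inequality is available for signed sums, and an induction on scales takes its place.

Section~\ref{sest} gives the estimates on $T$ and $D^t$ and derives Theorem~\ref{main} from Theorem~\ref{mainD}. Section~\ref{sdev} proves \eqref{varD} and \eqref{devD}, and Section~\ref{sexp} proves \eqref{bias}. The letter $C$ denotes constants that may change from line to line.

\section{Some estimates}\label{sest}

\subsection{Classical estimates}

The facts in this subsection are standard; see \cite{AW}. We drop the index $z$. Since $V_0$ has a bounded density,
\begin{equation}\label{cs}
\forall s\in(0,1)\qquad c_s:=\sup_{r\in\mathbb C}\E|V_0-r|^{-s}<\infty.
\end{equation}

Let $\Im z>0$, and allow the potential to take the value $-i$ at finitely many sites. Fix a site $w$ and regard $G$ as a function of $v=V_w$. The Schur complement formula gives
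\begin{equation}\label{rankone}
G(x,y)=b_{xy}+\frac{a_xa_y}{v-\sigma},
\end{equation}
where $\sigma$, $a_x$ and $b_{xy}$ do not depend on $v$, and $\Im\sigma>0$, $a_w=1$, $b_{xw}=b_{wy}=0$.

Let $G,G'$ be the Green functions of two real potentials $U,U'$, and let $S$ be a finite set. If $U=U'$ outside $S$, the resolvent identity reads
\begin{equation}\label{resolvent}
G'(x,y)-G(x,y)=\sum_{w\in S}G'(x,w)(U_w-U'_w)G(w,y).
\end{equation}
If instead $U=U'$ on $S$ and $x\in S$, Green's formula reads
\begin{equation}\label{green}
G'(x,y)-\mathbf 1_S(y)G(x,y)=\sum_{\substack{w\in S,\ w'\notin S\\ w\sim w'}}\big[G(x,w')G'(w,y)-G(x,w)G'(w',y)\big].
\end{equation}
To get it, multiply $(H-z)G(x,\cdot)=\delta_x$ by $G'(\cdot,y)$ and $(H'-z)G'(\cdot,y)=\delta_y$ by $G(x,\cdot)$, subtract, and sum over $S$. Both sums are finite, so both identities remain true for boundary values.

\subsection{Estimates for the Green function}

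The first lemma plays the role of the Antal--Pisztora estimate. Neither it nor the next one uses \eqref{loc}.

\begin{lemma}\label{neg}
Let $s=\min(\kappa,1)/4$. There is $\rho\ge1$ such that, for all $x,y$,
$$\E|G(x,y)|^{-s}\le e^{s\rho(|x-y|+1)}.$$
\end{lemma}

\begin{proof}
By Fatou's lemma, it suffices to treat $\Im z>0$ with constants that depend only on a bound for $|z|$. Let $\pi$ be a shortest lattice path from $x$ to $y$. Let $\Pi$ consist of $\pi$ and its neighbours, and let $\Pi'$ be the set of sites outside $\Pi$ that have a neighbour in $\Pi$. Both sets have at most $C(|x-y|+1)$ points.

We first make $\Pi'$ absorbing. Fix $w\in\Pi'$. By \eqref{rankone}, as a function of $v=V_w$ the number $G(x,y)$ has the form $g(v)=(pv+q)/(v-\sigma)$, and $|-i-\sigma|\ge1$. If $p\ne0$ and $r=-q/p$, then for real $v\neq r$
$$\left|\frac{g(-i)}{g(v)}\right|\le\Big(1+\frac{|v+i|}{|v-r|}\Big)(1+|v+i|)\le(2+|v|)^2\Big(1+\frac1{|v-r|}\Big).$$
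If $p=0$ and $q\ne0$, the ratio is at most $2+|v|$. By Cauchy--Schwarz and \eqref{cs}, integration over $V_w$ alone gives $\E|g(V_w)|^{-s}\le C|g(-i)|^{-s}$, which is trivial if $p=q=0$. We do this for the sites of $\Pi'$ one after another, and get
$$\E|G(x,y)|^{-s}\le C^{|\Pi'|}\,\E|\tilde G(x,y)|^{-s},$$
where $\tilde G$ is the Green function of the operator $\tilde H$ whose potential is $-i$ on $\Pi'$ and $V$ elsewhere.

Let $\mathcal R$ be the resolvent at $z$ of the restriction of $\tilde H$ to $\Z^d\setminus\Pi$. If $f$ is supported in $\Pi'$ and $\varphi=\mathcal Rf$, then
$$\|\mathbf 1_{\Pi'}\varphi\|^2\le|\Im\langle\varphi,f\rangle|\le\|\mathbf 1_{\Pi'}\varphi\|\,\|f\|.$$
So $\|\mathbf 1_{\Pi'}\mathcal R\mathbf 1_{\Pi'}\|\le1$. The restriction of $\tilde G$ to $\Pi\times\Pi$ is the inverse of the matrix
$$M=H_\Pi-z-\Gamma^{\mathsf T}\mathcal R\Gamma,$$
where $H_\Pi$ is the restriction of $H$ to $\Pi$ and $\Gamma$ is the adjacency matrix from $\Pi$ to $\Pi'$. The last term has norm at most $4d^2$, does not depend on $(V_v)_{v\in\Pi}$, and vanishes on the rows and columns indexed by $\pi$.

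By Cramer's rule, $\tilde G(x,y)=\pm P/\det M$, where $P$ is the minor of $M$ without row $y$ and column $x$. Hadamard's inequality gives $|\det M|\le\prod_{v\in\Pi}(|V_v|+C)$, so $\E|\det M|^{2s}\le C^{|\Pi|}$.

The minor $P$ is affine in each $V_v$, $v\in\Pi\setminus\pi$. The coefficient of the product of all these variables is, up to a sign, the corresponding minor of $H_\pi-z$. As $\pi$ is a shortest path, $H_\pi-z$ is tridiagonal with off-diagonal entries $1$, so this coefficient is $\pm1$. If we write $P=V_vP_1+P_0$ and integrate over $V_v$, then \eqref{cs} bounds the integral of $|P|^{-2s}$ by $c_{2s}|P_1|^{-2s}$. By induction, $\E|P|^{-2s}\le c_{2s}^{|\Pi\setminus\pi|}$. The Cauchy--Schwarz inequality concludes the proof.
\end{proof}

In particular, $G(x,y)\ne0$ almost surely. The second lemma says that the triangle inequality for $T$ fails only by an amount with an exponential tail.

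\begin{lemma}\label{triangle}
For $s\in(0,1)$ and all $x,w,y$,
$$\E\left|\frac{G(x,w)G(w,y)}{G(x,y)}\right|^s\le2c_s.$$
\end{lemma}

\begin{proof}
Again we may assume $\Im z>0$. By \eqref{rankone}, the ratio equals $1/(V_w-\sigma)$ if $b_{xy}=0$. Otherwise it equals
$$\frac1{V_w-\sigma}-\frac1{V_w-r},\qquad r=\sigma-\frac{a_xa_y}{b_{xy}}.$$
Integrate over $V_w$ and use \eqref{cs}.
\end{proof}

From now on we assume \eqref{loc}. By Jensen's inequality, we may fix a single $s\in(0,\kappa]$, and $\alpha\in(0,1]$, such that for all $x,w,y$
\begin{equation}\label{expo}
\begin{gathered}
\E e^{sT(x,y)}\le e^{s\rho(|x-y|+1)},\qquad \E e^{-sT(x,y)}\le Ce^{-s\alpha|x-y|},\\
\E e^{s[T(x,y)-T(x,w)-T(w,y)]}\le C.
\end{gathered}
\end{equation}
In particular,
\begin{equation}\label{Lfour}
\|T(x,y)\|_4\le C(1+|x-y|).
\end{equation}

\begin{defi}
Given $N$ and $t$, a potential $U$ is \emph{regular} if, for all $u,v,w\in\Lambda_N$,
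\begin{gather*}
\alpha|u-v|-t\le T(u,v)\le\rho|u-v|+t,\\
T(u,v)\le T(u,w)+T(w,v)+t,\qquad |U_w|\le e^t,
\end{gather*}
where $T$ is computed from $U$.
\end{defi}

By \eqref{expo} and Markov's inequality, $V$ fails to be regular with probability at most $C|\Lambda_N|^3e^{-st}$. We shall always take $N\ge2$ and $C_*\log N\le t\le N$, where $C_*$ is so large that
\begin{equation}\label{preg}
t\ge\rho,\qquad e^t\ge8d|\Lambda_N|,\qquad\P(V\text{ is not regular})\le e^{-st/2}.
\end{equation}

\begin{coro}\label{cross}
Let the potential be regular, $S\subset\Lambda_{N-1}$, $x\in S$ and $y\in\Lambda_N\setminus S$. There is a site $w\in S$, with a neighbour outside $S$, such that
$$T(x,y)\ge T(x,w)+T(w,y)-4t.$$
\end{coro}

\begin{proof}
Formula \eqref{green} with $U=U'$ expresses $G(x,y)$ as a sum of at most $4d|\Lambda_N|\le e^t$ products. Hence, for some neighbours $w\in S$ and $w'\notin S$, one of $T(x,w')+T(w,y)$ and $T(x,w)+T(w',y)$ is at most $T(x,y)+t$. By regularity, replacing $w'$ by $w$ costs at most $\rho+2t\le3t$.
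\end{proof}

\subsection{Estimates for the modified distance $D^t$}

We set $K=\rho+2$. A black edge whose length is infinite or undefined is omitted.

\begin{lemma}\label{close}
For every potential and all $u\ne v$ in $\Lambda_N$,
\begin{equation}\label{red}
t\le D^t(u,v)\le K(|u-v|+t).
\end{equation}
If the potential is regular, then
\begin{equation}\label{DT}
\forall u,v\in\Lambda_N\qquad|D^t(u,v)-T(u,v)|\le2t.
\end{equation}
If $C_*$ is large enough, then $\|D^t(0,y)-T(0,y)\|_2\le3t$ for all $y\in\Lambda_N$.
\end{lemma}

\begin{proof}
Every edge has length at least $t$, and $\lceil|u-v|/t\rceil$ red edges suffice to join $u$ to $v$. This gives \eqref{red}.

For a regular potential, no red edge is shorter than the black edge with the same endpoints. Along a path of black edges from $u$ to $v\ne u$, the extra length $t$ of each edge pays for one use of the approximate triangle inequality. Thus $T(u,v)\le D^t(u,v)$. Conversely, $D^t(u,v)\le T(u,v)^++t\le T(u,v)+2t$. Since also $|T(u,u)|\le t$, we obtain \eqref{DT}.

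Finally, \eqref{Lfour}, \eqref{preg}, \eqref{red} and \eqref{DT} give $\|D^t(0,y)-T(0,y)\|_2\le2t+CNe^{-st/8}$.
\end{proof}

\subsection{Proof of Theorem~\ref{main}}\label{sproof}

Let $n=|y|$ be large. By \eqref{varD} and Lemma~\ref{close},
$$\Var T(0,y)\le2\Var D^t(0,y)+18t^2\le Ctn.$$
Taking $t$ of order $\log n$ gives \eqref{var}. Bounded values of $n$ are covered by \eqref{Lfour}.

We next show that, for all $y\ne0$,
\begin{equation}\label{centred}
\forall\lambda\ge C\log(1+|y|)\qquad\P\big(|T(0,y)-h(y)|>\lambda\sqrt{|y|}\big)\le Ae^{-B\lambda}.
\end{equation}
By \eqref{expo}, $\E e^{s|T(0,y)-h(y)|}\le e^{Cn}$. This settles the case of bounded $n$ and the case $\lambda>n$. Otherwise, take $t=\lceil\lambda\rceil$. If $V$ is regular, Lemma~\ref{close} shows that the event in \eqref{centred} implies
$$|D^t(0,y)-\E D^t(0,y)|>\lambda\sqrt n-5t\ge\tfrac12\lambda\sqrt n.$$
So \eqref{centred} follows from \eqref{devD} and \eqref{preg}. We have not used \eqref{bias} so far. Together, \eqref{centred} and \eqref{bias} give \eqref{moder}.

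For each fixed $E\in\mathcal L$, \eqref{moder} and the Borel--Cantelli lemma show that almost surely
\begin{equation}\label{as}
\log|G_E(0,y)|=-\gamma_E(y)+O\big(\sqrt{|y|}\log|y|\big).
\end{equation}
We pass to the random eigenvalues by the spectral averaging argument of Simon and Wolff \cite{SW}; for the simplicity of eigenvalues, compare \cite{Si}. Note that $\mathcal L$ is a Borel set, and that $\gamma_E(y)=\lim_m h(my)/m$ is a Borel function of $E\in\mathcal L$.

Fix a site $w$. By \eqref{rankone}, $\varphi_w(y;z)=G_z(y,w)/G_z(w,w)$ does not depend on $V_w$ when $\Im z>0$. Let $\mathcal N_w$ be the union of the following two sets:
\begin{itemize}
\item the eigenvalues of the restriction of $H$ to $\Z^d\setminus\{w\}$;
\item the energies $E\in\mathcal L$ for which the limits $\varphi_w(y;E+i0)$ do not all exist, or do not satisfy the asymptotics \eqref{as}.
\end{itemize}
The set $\mathcal N_w$ does not depend on $V_w$. By \eqref{as}, translation invariance and Fubini's theorem, it is almost surely Lebesgue-null. Let $\mu_w$ be the spectral measure of $H$ at $\delta_w$. The spectral averaging formula \cite{SW} states that the integral of $\mu_w$ with respect to $dV_w$ over $\R$ is Lebesgue measure. Since $V_w$ has a density, almost surely $\mu_w(\mathcal N_w)=0$ for all $w$.

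On this event, let $E\in\mathcal L$ be an eigenvalue with eigenfunction $\psi$, and choose $w$ with $\psi(w)\ne0$. Then $\mu_w(\{E\})>0$, so $E\notin\mathcal N_w$. Hence no eigenfunction for $E$ vanishes at $w$, and $E$ is simple. As $\eta\downarrow0$, the operator $-i\eta(H-E-i\eta)^{-1}$ converges strongly to the projection onto $\psi$. Therefore $\psi(y)/\psi(w)=\varphi_w(y;E+i0)$, which proves \eqref{eigen}. \qed

\section{Moderate deviations}\label{sdev}

In this section we prove \eqref{varD} and \eqref{devD}. For a potential $U$, we write $D_U(x)$ for the distance $D^t(0,x)$ computed from $U$. We need three deterministic facts, each valid up to an error $O(t)$. A ball is determined by the potential inside it. Balls grow at bounded speed. And a change of potential affects distances no more than it does on the set where the change was made.

\begin{lemma}\label{three}
There is an integer $C_0$, depending only on $\alpha$ and $\rho$, such that the following holds for all regular potentials $U,U'$ and all $a\ge0$.
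\begin{enumerate}
\item[(i)] Suppose that $0\in S\subset\Lambda_{N-1}$, that $U=U'$ on $S$, and that $D_U\ge a$ on $\Lambda_N\setminus S$. Then $|D_U\wedge a-D_{U'}\wedge a|\le C_0t$ on $\Lambda_N$.
\item[(ii)] If $\{D_U\le a\}\subset\Lambda_{N-1}$, then for all $x\in\Lambda_N$,
$$\dist\big(x,\{D_U\le a\}\big)\le C_0\big((D_U(x)-a)^++t\big).$$
\item[(iii)] If $U=U'$ outside a set $S\subset\Lambda_N$, then
$$\max_{\Lambda_N}|D_U-D_{U'}|\le\max_S|D_U-D_{U'}|+C_0t.$$
\end{enumerate}
\end{lemma}

Here $\dist$ refers to the supremum norm, and a maximum over the empty set is $0$.

\begin{proof}
Write $G,T$ for the objects attached to $U$, and $G',T'$ for those attached to $U'$.

(i) If $w\in S$ has a neighbour outside $S$, a red edge shows that $D_U(w)\ge a-Kt$. By \eqref{DT}, we have $|G(0,\cdot)|\le e^{-a+(K+2)t}$ at such sites and on $\Lambda_N\setminus S$. Moreover $|G'|\le e^t$ on $\Lambda_N\times\Lambda_N$. So \eqref{green} and \eqref{preg} give, for all $x\in\Lambda_N$,
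$$|G'(0,x)-G(0,x)|\le e^{-b},\qquad b=a-(K+4)t.$$
It follows that $|T(0,x)\wedge b-T'(0,x)\wedge b|\le\log2\le t$. By \eqref{DT}, the number $T(0,x)\wedge b$ differs from $D_U(x)\wedge a$ by at most $(K+6)t$, and likewise for $U'$. Thus (i) holds if $C_0\ge2K+13$.

(ii) Let $S=\{D_U\le a\}$ and $x\notin S$. Corollary~\ref{cross} provides $w\in S$, with a neighbour outside $S$, such that $T(w,x)\le T(0,x)-T(0,w)+4t$. As above, $D_U(w)\ge a-Kt$. By \eqref{DT} and regularity,
$$\alpha|w-x|\le T(w,x)+t\le D_U(x)-a+(K+9)t.$$

(iii) Let $m=\max_S|D_U-D_{U'}|$ and $x\in\Lambda_N$. If $|G(0,x)|\ge\frac12|G'(0,x)|$, then $D_U(x)\le D_{U'}(x)+5t$ by \eqref{DT}. Otherwise, the sum in \eqref{resolvent} has modulus at least $\frac12|G'(0,x)|$. Since $|U_w-U'_w|\le2e^t$ and $4|\Lambda_N|\le e^t$, some $w\in S$ satisfies
$$T'(0,w)+T(w,x)\le T'(0,x)+2t.$$
Using the triangle inequality for the distance $D^t$ attached to $U$, and then \eqref{DT}, we obtain
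\begin{align*}
D_U(x)&\le D_{U'}(w)+m+D^t(w,x)\\
&\le T'(0,w)+T(w,x)+m+4t\le D_{U'}(x)+m+8t.
\end{align*}
The roles of $U$ and $U'$ can be exchanged.
\end{proof}

Now fix $y$, with $n=|y|$ large, and $t\in[C\log n,n]$. Set
$$J=\lceil K(n+t)/t\rceil,\qquad R=C_0(4C_0+2)t.$$
Then $Jt\le(2K+1)n$. We take $N=Ln$, where the integer $L$ is a constant large enough that
\begin{equation}\label{chooseL}
(J+3)t/\alpha+R\le N-1.
\end{equation}

The balls of $D_V$ depend on the whole potential, so they cannot be used directly to define a filtration. We guess them instead, filling the unexplored region with independent noise. Let $V',V^{(0)},V^{(1)},\dots$ be independent copies of $V$. Write $[U,U']_S$ for the potential equal to $U$ on $S$ and to $U'$ elsewhere. Starting from $S_0=\varnothing$, define recursively
\begin{align*}
U_j&=[V,V^{(j)}]_{S_j},\\
Q_j&=\{x\in\Lambda_N:\ D_{U_j}(x)\le(j-3C_0)^+t\},\\
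S_{j+1}&=S_j\cup\{x\in\Lambda_N:\ \dist(x,Q_j)\le R\}.
\end{align*}
Note that $0\in Q_j$, and that $Q_j=\{0\}$ if $j\le3C_0$. Finally, set
$$W_j=[V,V']_{S_j}\quad(0\le j\le J),\qquad W_{J+1}=V.$$

By induction on $j$, the event $\{S_j=S\}$ depends only on $(V_x)_{x\in S}$ and on $V^{(0)},\dots,V^{(j-1)}$. Exchanging the values of $V$ outside $S$ with those of $V^{(j)}$, or with those of $V'$, preserves both this event and the joint law. Summing over $S$, we see that \emph{each $U_j$ and each $W_j$ has the law of $V$}. Let $\mathcal A$ be the event that $V$ and all the $U_j,W_j$ with $j\le J$ are regular. By \eqref{preg}, if the constant in the condition $t\ge C\log n$ is large enough,
\begin{equation}\label{pA}
\P(\mathcal A^c)\le(2J+3)e^{-st/2}\le n^{-4}e^{-st/4}.
\end{equation}

\begin{lemma}\label{incr}
There is a constant $C_1$ such that, on $\mathcal A$,
$$\forall j\in\{0,\dots,J\}\qquad|D_{W_{j+1}}(y)-D_{W_j}(y)|\le C_1t.$$
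\end{lemma}

\begin{proof}
For a regular potential $U$, we have $D_U(x)\ge\alpha|x|-3t$. By \eqref{chooseL}, the sets $S_0,\dots,S_J$ and $\{D_V\le Jt\}$ are therefore contained in $\Lambda_{N-1}$.

We first prove by induction that, for $0\le j\le J$,
\begin{equation}\label{inv}
D_V\ge jt\quad\text{on }\Lambda_N\setminus S_j.
\end{equation}
Observe that \eqref{inv} implies, for every regular $U$ equal to $V$ on $S_j$,
\begin{equation}\label{agree}
|D_V\wedge jt-D_U\wedge jt|\le C_0t\quad\text{on }\Lambda_N.
\end{equation}
This is trivial for $j=0$. For $j\ge1$ it is Lemma~\ref{three}(i), since $0\in S_j$.

Property \eqref{inv} is clear for $j=0$. Assume it for some $j<J$, and let $F=\{D_V\le(j-4C_0)^+t\}$. Then $F\subset Q_j$: either $F=\{0\}$, or $j>4C_0$ and we apply \eqref{agree} to $U_j$. If $D_V(x)<(j+1)t$, Lemma~\ref{three}(ii) gives $\dist(x,F)\le R$, so $x\in S_{j+1}$. This proves \eqref{inv} for $j+1$.

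Now let $j<J$, let $U$ be $W_j$ or $W_{j+1}$, and let $w\in S_{j+1}\setminus S_j$. The potential $U$ equals $V$ on $S_j$, so \eqref{inv} and \eqref{agree} give $D_U(w)\ge(j-C_0)t$. On the other hand, $w$ lies within distance $R$ of a point $x\in Q_j$. We claim that $D_U(x)\le jt$. This is clear if $x=0$. Otherwise $j>3C_0$, and \eqref{agree}, applied to $U_j$ and to $U$, gives $D_U(x)\wedge jt\le(j-C_0)t$. Joining $x$ to $w$ by red edges, we conclude that
$$(j-C_0)t\le D_U(w)\le jt+K(R+t).$$
The potentials $W_j$ and $W_{j+1}$ coincide outside $S_{j+1}\setminus S_j$. By Lemma~\ref{three}(iii),
$$|D_{W_{j+1}}(y)-D_{W_j}(y)|\le2C_0t+K(R+t)=:C_1t.$$

For $j=J$, both $D_V(y)$ and $D_{W_J}(y)$ are at most $K(n+t)\le Jt$ by \eqref{red}. So \eqref{agree} shows that they differ by at most $C_0t$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{mainD}, estimates \eqref{varD} and \eqref{devD}]
Let $X=D_V(y)=D^t(0,y)$. For $j\le J$, let $\mathcal F_j$ be generated by all the $V^{(i)}$, by $S_j$ and by $(V_x)_{x\in S_j}$. Let $\mathcal F_{J+1}=\mathcal G$ be generated by $V$ and all the $V^{(i)}$. This is a filtration, because $S_0,\dots,S_j$ can be recomputed from the $V^{(i)}$ and $(V_x)_{x\in S_j}$.

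Given $\mathcal F_j$, $j\le J$, the values of $V$ outside $S_j$ are i.i.d.\ with their original law. Hence
$$\E[X\mid\mathcal F_j]=\E[D_{W_j}(y)\mid\mathcal G]\quad(0\le j\le J+1),\qquad\E[X\mid\mathcal F_0]=\E X.$$
Thus $X-\E X=\sum_{j=0}^J\Delta_j$, where the
$$\Delta_j=\E\big[D_{W_{j+1}}(y)-D_{W_j}(y)\mid\mathcal G\big]$$
are martingale differences. By \eqref{red}, $0\le D_U(y)\le2Kn$ for every $U$. So Lemma~\ref{incr} gives
$$|\Delta_j|\le C_1t+Z,\qquad Z=2Kn\,\P(\mathcal A^c\mid\mathcal G).$$
Since $J+1\le Cn/t$, we deduce from \eqref{pA} that
$$\Var X=\sum_{j=0}^J\E\Delta_j^2\le(J+1)\big(2C_1^2t^2+8K^2n^2\P(\mathcal A^c)\big)\le Ctn.$$
This is \eqref{varD}.

Let $\bar\Delta_j$ be $\Delta_j$ truncated to $[-C_1t,C_1t]$, and let $\tilde\Delta_j=\bar\Delta_j-\E[\bar\Delta_j\mid\mathcal F_j]$. The $\tilde\Delta_j$ are martingale differences bounded by $2C_1t$. Since $|\Delta_j-\bar\Delta_j|\le Z$ and $\E[\Delta_j\mid\mathcal F_j]=0$, we have $\E|\Delta_j-\tilde\Delta_j|\le2\E Z$. For $u\ge2$, the Azuma--Hoeffding and Markov inequalities give
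\begin{align*}
\P(|X-\E X|>u)&\le\P\Big(\Big|\sum_j\tilde\Delta_j\Big|>\frac u2\Big)+\P\Big(\sum_j|\Delta_j-\tilde\Delta_j|>1\Big)\\
&\le2\exp\Big(-\frac{u^2}{32(J+1)C_1^2t^2}\Big)+2(J+1)\E Z.
\end{align*}
With \eqref{pA}, this proves \eqref{devD}.
\end{proof}

\section{Asymptotic behaviour of the expectation}\label{sexp}

It remains to prove \eqref{bias}. We may now use \eqref{centred}, which was derived from \eqref{devD}.

The function $h$ is even. By \eqref{expo}, Jensen's inequality and translation invariance, there is $C_2\ge0$ such that
\begin{equation}\label{sub}
\alpha|x|-C_2\le h(x)\le\rho(|x|+1),\qquad h(x+y)\le h(x)+h(y)+C_2.
\end{equation}
So $h+C_2$ is subadditive, and by Fekete's lemma
$$\gamma(x)=\lim_{m\to\infty}\frac{h(mx)}m=\inf_{m\ge1}\frac{h(mx)+C_2}m$$
exists. The function $\gamma=\gamma_z$ is even, homogeneous and subadditive, and $\alpha|x|\le\gamma(x)\le\rho|x|$. It therefore extends to a norm on $\R^d$. Moreover,
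$$e(x):=h(x)+C_2-\gamma(x)\ge0,$$
which is the lower bound in \eqref{bias}.

For the upper bound, Alexander's idea \cite{Al} is to write $x$ as a positive combination of increments on which $h$ is nearly optimal. We obtain such a combination by duality from the next proposition. Put $\theta(\ell)=\sqrt\ell\log\ell$.

\begin{lemma}\label{dual}
There are constants $C_3,\ell_0$ with the following property. If $\ell\ge\ell_0$ is an integer and $f$ is a linear form on $\R^d$ such that
\begin{equation}\label{Pl}
f(u)+C_3\theta(\ell)\le h(u)\qquad\text{for all }u\in\Z^d\text{ with }|u|=\ell,
\end{equation}
then $f\le\gamma$ on $\Z^d$.
\end{lemma}

\begin{proof}
We first show that \eqref{Pl} at scale $\ell$ implies \eqref{Pl} at scale $n=\ell^2$. Fix $y$ with $|y|=n$. Take $N=(\lceil(\rho+2)/\alpha\rceil+3)n$ and $t=\lceil C\log n\rceil$. By \eqref{preg}, \eqref{centred} and a union bound, we can choose $C$ and a constant $C_4$ so that, for large $\ell$, the following event has probability at least $1-n^{-4}$: the potential $V$ is regular, and
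$$T(u,v)\ge h(v-u)-C_4\theta(\ell)\qquad\text{for all }u,v\in\Lambda_N\text{ with }|u-v|=\ell.$$
We set $C_3=C_4+2$ and work on this event.

We build a skeleton starting from $x_0=0$. As long as $|x_i-y|>\ell$, Corollary~\ref{cross}, applied to $S=\Lambda_\ell(x_i)$, gives a point $x_{i+1}$ with $|x_{i+1}-x_i|=\ell$ and
\begin{equation}\label{step}
T(x_i,y)\ge T(x_i,x_{i+1})+T(x_{i+1},y)-4t.
\end{equation}
For large $\ell$, each step decreases $T(x_i,y)$ by at least $\alpha\ell-5t\ge1$. In particular $T(x_i,y)\le\rho n+t$, so $|x_i-y|\le(\rho+2)n/\alpha$. The boxes $\Lambda_\ell(x_i)$ thus stay in $\Lambda_{N-1}$, as the corollary requires. Since $T\ge-t$, the construction stops at some index $k$. Then $|x_k-y|\le\ell$, and hence $k\ge\ell-1$.

By \eqref{Pl}, for large $\ell$,
$$T(x_i,x_{i+1})-4t\ge f(x_{i+1}-x_i)+2\theta(\ell)-4t\ge f(x_{i+1}-x_i)+\theta(\ell).$$
Also, \eqref{Pl} and \eqref{sub} bound $f$ by $2\rho\ell$ at the corners of $[-\ell,\ell]^d$, so $|f|\le2\rho\ell$ on this cube. Summing \eqref{step} over $i$, we get
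$$T(0,y)\ge f(y)+(\ell-1)\theta(\ell)-2\rho\ell-t\ge f(y)+C_3\theta(n)+1.$$
The last inequality holds for large $\ell$ because $\theta(n)=2\ell\log\ell$. The right-hand side is $O(n)$. So, by \eqref{Lfour} and Cauchy--Schwarz, the exceptional event lowers the resulting bound on $h(y)$ by at most $Cn\cdot n^{-2}\le1$. This proves \eqref{Pl} at scale $n$.

By iteration, $f(u)\le h(u)$ whenever $|u|=\ell_j:=\ell^{2^j}$ for some $j$. Let $x\in\Z^d\setminus\{0\}$ and $m_j=\lfloor\ell_j/|x|\rfloor$. Choose $u_j\in\Z^d$ with $|u_j|=\ell_j$ and $|u_j-m_jx|\le|x|$. By \eqref{sub}, $h(m_jx)-m_jf(x)$ is bounded below uniformly in $j$. Dividing by $m_j$ gives $\gamma(x)\ge f(x)$.
\end{proof}

\begin{proof}[Proof of the upper bound in \eqref{bias}]
Let $|x|$ be large and $\ell=\lfloor|x|/(2d)\rfloor$. For $u\in\Z^d$ with $|u|=\ell$, put $c(u)=h(u)-C_3\theta(\ell)$. By \eqref{sub}, $c(u)\ge\alpha\ell/2$. Linear programming duality and Lemma~\ref{dual} give
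\begin{multline*}
\min\Big\{\sum_{|u|=\ell}a_uc(u):\ a_u\ge0,\ \sum_{|u|=\ell}a_uu=x\Big\}\\
=\max\{f(x):\ f\text{ is linear and satisfies \eqref{Pl}}\}\le\gamma(x).
\end{multline*}
The minimum is attained with at most $d$ non-zero coefficients. We can therefore write
$$x=\sum_{i=1}^da_iu_i,\qquad a_i\ge0,\qquad|u_i|=\ell,\qquad\sum_ia_ic(u_i)\le\gamma(x).$$
In particular, $\sum_ia_i\le2\gamma(x)/(\alpha\ell)\le C$.

Let $\{a_i\}$ be the fractional part of $a_i$, and let
$$r=\sum_i\{a_i\}u_i=x-\sum_i\lfloor a_i\rfloor u_i\in\Z^d.$$
Then $|r|\le d\ell\le|x|/2$. The function $\bar h=h+C_2$ is subadditive and dominates $\gamma$, so
\begin{align*}
\bar h(x)&\le\sum_ia_i\bar h(u_i)-\sum_i\{a_i\}\bar h(u_i)+\bar h(r)\\
&\le\gamma(x)+\big(C_3\theta(\ell)+C_2\big)\sum_ia_i-\gamma(r)+\bar h(r).
\end{align*}
In other words, $e(x)\le e(r)+C\sqrt{|x|}\log|x|$ with $|r|\le|x|/2$. We iterate until the remainder lies in a fixed box, on which $e$ is bounded. The errors are dominated by a geometric series, and hence $e(x)\le C\sqrt{|x|}\log(1+|x|)$ for all $x\ne0$. This completes the proof of Theorem~\ref{mainD}.
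\end{proof}

\end{document}
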